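# The Liouville property is stable for linear and metabelian groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** The stability problem asks whether the existence of non-constant bounded harmonic functions on a Cayley graph is independent of the generating set. We prove that it is for all finitely generated linear groups, over any commutative ring, and for all finitely generated virtually nilpotent-by-abelian groups. We also give an algebraic criterion for the Liouville property in these classes. This proves a conjecture of Erschler and Frisch, who had settled linear groups over fields of positive characteristic.

## 1. Introduction

A probability measure $\mu$ on a countable group $G$ is *non-degenerate* if its support generates $G$ as a semigroup. It is *Liouville* if every bounded function with $h(g)=\sum_x h(gx)\mu(x)$ is constant, that is, if its Poisson boundary is trivial.

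The *stability problem*, attributed to Varopoulos, asks whether the non-degenerate, symmetric, finitely supported measures on a finitely generated group are either all Liouville or all non-Liouville. It is open in general; see [EF, Go].

### Previous results

Kaimanovich and Vershik [KV] showed that simple random walk on the lamplighter group over $\mathbb Z^d$ is Liouville exactly when $d\le2$. Brofferio and Schapira [BS] described the Poisson boundary for $GL_d(\mathbb Q)$ under a first moment condition.

Erschler and Frisch [EF] solved the stability problem for linear groups over fields of positive characteristic. In characteristic zero they proved a sufficient condition for the Liouville property and conjectured that it is necessary [EF, Question 1]. They left open the case of Krull dimension 3, apart from some examples.

Erschler, Frisch and Rychnovsky [EFR] proved that the two-dimensional torsion-free Baumslag group is not Liouville. They did the same for $\big(\mathbb Z[x_1^{\pm1},x_2^{\pm1},x_3^{\pm1}]/(p)\big)\rtimes\mathbb Z^3$ when $p$ has their "spaced polynomial property". Lind and Schmidt [LS] proved a related independence theorem for atoral polynomials. Our proof does not use the spaced polynomial property, and it allows an acting group of any rank.

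### Results

Let $G$ be finitely generated. Suppose it has a finite-index subgroup $G_0$ with a nilpotent normal subgroup $N$ such that $A=G_0/N$ is abelian. Fix normal subgroups
$$N=N_1\supset\dots\supset N_{c+1}=1$$
of $G_0$ with $[N,N_i]\subset N_{i+1}$. Each $N_i/N_{i+1}$ is a $\mathbb ZA$-module under conjugation.

Say that an integral domain $D=\mathbb ZA/\mathfrak p$ *occurs* if it is a subquotient of one of these modules. Let $\Lambda_D$ be the image of $A$ in $D^\times$. The Krull dimension $\dim D$ equals the transcendence degree of $D$ in positive characteristic, and the transcendence degree plus one in characteristic zero. Put
$$\kappa=\max_{D\text{ occurs}}\ \min\{\dim D,\ \operatorname{rank}\Lambda_D\},$$
with $\kappa=0$ if $N=1$.

**Theorem 1.**

(a) *If $\kappa\le2$, every non-degenerate symmetric measure on $G$ with finite second moment is Liouville.*

(b) *If $\kappa\ge3$, no non-degenerate measure on $G$ with finite entropy is Liouville.*

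**Corollary 2 (stability).** *Let $G$ be a finitely generated group that is linear over a commutative ring, or virtually nilpotent-by-abelian (for example, metabelian). The following are equivalent:*

1. *some non-degenerate measure of finite entropy on $G$ is Liouville;*
2. *every non-degenerate symmetric measure on $G$ with finite second moment is Liouville.*

*These properties pass to finitely generated subgroups of $G$.*

In Section 7 we also deduce a positive answer to [EF, Question 1].

For linear groups over fields, part (a) is due to [EF], as is part (b) when the transcendence degree is at least 3. We include short proofs of both. The new content is the whole remaining case of (b), with no moment assumption, and the classification and stability results that follow.

### Method

Like [BS], we follow the walk at places of its coefficient field, and decide the boundary question by entropy. In the open case the field has transcendence degree 2 over $\mathbb Q$. Two geometric valuations give a planar random walk. If some leading coefficient is not a root of unity, an archimedean or $p$-adic place supplies a third coordinate, and hence transience.

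All leading coefficients may, however, be roots of unity. This happens for $\Lambda_D=\langle u_1,u_2,1+u_1+u_2\rangle$, and it requires a new argument. A planar walk returns to a small window at widely separated time scales. We evaluate at complex places close to the centre of the valuations, at a distance adapted to each scale, and show that different returns cannot cancel.

### Conventions

We use three standard facts [Fu, KV].

* A finite-entropy measure $\nu$ is Liouville if and only if $\mathrm H(\nu^{*t})=o(t)$.
* The convolution powers of $(\delta_e+\mu)/2$ have the same bounded harmonic functions as $\mu$.
* The first-return measure of $\mu$ on a finite-index subgroup is Liouville if and only if $\mu$ is. It inherits non-degeneracy, symmetry, finite entropy and finite second moment.

We may therefore assume $G=G_0$ in Theorem 1. The letters $c,C$ denote positive constants that may change from line to line.

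## 2. Reduction to a walk on an abelian group

A family in an abelian group is *dissociated* if no non-empty finite subfamily has a vanishing sum with signs $\pm1$. Equivalently, its finite subset sums are distinct.

**Proposition 3.** *Let $D=\mathbb ZA/\mathfrak p$ be a domain with $\dim D\ge3$ and $\operatorname{rank}\Lambda_D\ge3$. Write $x^a$ for the image of $a\in A$. There is a finite set $\Omega\subset A$ with the following property.*

*Let $(S_t)$ be a random walk on $A$ whose step law charges every point of $\Omega$. Then there are an integer $L\geq1$ and a random set $\mathcal T\subset\{L,2L,\dots\}$, determined by the walk and independent auxiliary randomness, such that:*

1. *almost surely, $(x^{S_i})_{i\in\mathcal T}$ is dissociated in $D$;*
2. *$\mathbb P(i\in\mathcal T\mid S_1,\dots,S_i)\ge\frac12$ for every $i\in\{L,2L,\dots\}$.*

Sections 3–5 prove this proposition. To apply it we mark certain steps of the walk, as in [Er, EF, EFR].

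Suppose $D$ is a normal subgroup of $G$ contained in the centre of $N$, with its natural $A$-action. Let $f\in D$ be non-zero, and let $\nu$ be a measure charging $e$ and $f$. Write
$$\nu=\eta\,\frac{\delta_e+\delta_f}2+(1-\eta)\nu',\qquad 0<\eta<1 .$$
Mark each step independently with probability $\eta$. The $i$-th increment is $f^{\epsilon_i}$ if the step is marked, where the $\epsilon_i$ are independent fair bits. Otherwise it has law $\nu'$.

Let $\omega$ record the marks and the unmarked increments. It determines the image $(S_t)$ in $A$ of the walk $(X_t)$. It also determines the product $X'_t$ of the unmarked increments up to time $t$. Writing $D$ additively, we have
$$X_t=F_t\cdot X_t',\qquad F_t=\sum_{i\le t,\ i\text{ marked}}\epsilon_i\,x^{S_i}f. \tag{1}$$

**Proof of Theorem 1(b).** Choose an occurring $D$ with dimension and rank at least 3. Bounded harmonic functions lift from quotients. After passing to a quotient, we may therefore assume that $D$ is a normal subgroup of $G$ that is central in $N$.

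Fix a non-zero $f\in D$. Let $\nu$ be a power of $(\delta_e+\mu)/2$ that charges $f$ and whose image in $A$ charges all of $\Omega$. Let $J_t$ be the set of marked times in $\mathcal T\cap[1,t]$.

Condition on $\omega$, on the auxiliary randomness, and on the bits with index outside $J_t$. By (1) and dissociation, $X_t$ is then uniform on $2^{|J_t|}$ elements. Given $S_1,\dots,S_i$, the mark at time $i$ is independent of the event $i\in\mathcal T$. Hence
$$\mathrm H(X_t)\ge \mathbb E|J_t|\,\log2\ge\frac\eta2\lfloor t/L\rfloor\log 2 .$$
The entropy criterion finishes the proof. ∎

## 3. Places

We begin the proof of Proposition 3. Let $k$ be the fraction field of $D$. The set $\Omega$ will always contain $0$ and a generating set of $A$.

**Lemma 4.** *Let $\psi:A\to\mathbb R^r$ be a homomorphism with $|\psi(S_t)|\to\infty$ almost surely. Suppose that a family $(x^a)$ is dissociated whenever the points $\psi(a)$ are at mutual distance at least 1. Then the conclusion of Proposition 3 holds for $(S_t)$.*

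*Proof.* Choose $L$ with $\mathbb P(|\psi(S_t)|\ge1\text{ for all }t\ge L)\ge\frac12$. Let $\mathcal T$ consist of the positive multiples $i$ of $L$ such that $|\psi(S_{i+t}-S_i)|\ge1$ for all $t\ge L$. ∎

The first hypothesis holds whenever $\psi(A)$ spans a space of dimension at least 3, because every genuinely three-dimensional random walk is transient [CF].

**Case 1: the transcendence degree is at least 3.** Choose three algebraically independent elements of $\Lambda_D$. Extend the lexicographic monomial valuation on the field they generate to a valuation $v$ of $k$. Then $v(\Lambda_D)\cong\mathbb Z^r$ with $r\ge3$. Elements with distinct valuations are dissociated, so Lemma 4 applies.

From now on $k$ has characteristic zero and transcendence degree 2. Choose $a_1,a_2\in A$ such that $y_i=x^{a_i}$ are algebraically independent, and put $a_1,a_2$ in $\Omega$. The next lemma is a form of Jung's classical argument.

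**Lemma 5.** *The field $k$ embeds in the field of meromorphic germs at $0\in\mathbb C^2$ so that*
$$x^a=\chi(a)\,u^{b(a)}e^{\ell_a(u)}\qquad(a\in A).$$
*Here $\chi:A\to\mathbb C^\times$ and $b:A\to\mathbb Z^2$ are homomorphisms, and $\ell_a$ is a holomorphic germ, additive in $a$, with $\ell_a(0)=0$. Moreover $\chi(a_i)=1$, $\ell_{a_i}=0$, and $b(a_1),b(a_2)$ are linearly independent.*

*Proof.* Take $P\in\mathbb Q[y_1,y_2][T]$ with distinct non-zero roots that include generators of $\Lambda_D$. Let $\Delta$ be the product of its leading coefficient, its constant coefficient and its discriminant.

Substitute $y_1=v_1$ and $y_2=v_1^hv_2$, with $h>\deg\Delta$. Then $\Delta$ becomes a monomial times a polynomial that does not vanish at $0$. So the roots of $P$ form a finite unramified cover of a product of two small punctured discs. This product has fundamental group $\mathbb Z^2$. A substitution $v_i=u_i^{h'}$ therefore makes all the roots single-valued, and $k$ embeds in the field they generate with $y_1,y_2$.

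Each root, and its inverse, becomes bounded after multiplication by a monomial. The resulting two functions extend holomorphically across the axes, and their product is a monomial. By unique factorization of germs, each root is a Laurent monomial times a unit. Taking logarithms of the units gives the formula. The last assertions hold because $y_1,y_2$ are independent monomials. ∎

**Case 2: $\chi(A)$ is infinite.** Some $\chi(a)$ is not a root of unity. The finitely generated field $\mathbb Q(\chi(A))$ then has an absolute value, archimedean or $p$-adic, with $|\chi(a)|_v\ne1$ [Ti, Lemma 4.1]. The image of $\psi=(b,\log|\chi|_v)$ spans $\mathbb R^3$.

Consider a signed sum of elements $x^a$ whose $\psi$-images are at mutual distance at least 1. The coefficient of the lexicographically smallest $u^{b(a)}$ is a signed sum of numbers $\chi(a)$. Their absolute values differ pairwise by factors of at least $e$, so the largest exceeds the sum of the others. The coefficient is thus non-zero, and Lemma 4 applies.

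**Case 3: $\chi(A)$ is finite.** Now $|\chi|=1$. Some $\ell_a$ is non-zero, because $\operatorname{rank}\Lambda_D\ge3$. This case occupies Sections 4 and 5.

## 4. Sums that cannot cancel

This section is deterministic.

### 4.1. Coordinates and norms

Write $\ell_a=\sum_b\tau_b(a)u^b$, where each $\tau_b:A\to\mathbb C$ is a homomorphism. The $\ell_a$ span a finite-dimensional complex vector space. Choose an integer $p\ge2$ such that its elements are determined by their coefficients of total degree less than $p$. Substitute
$$u_1=z^p,\qquad u_2=z^{p+1}w,\qquad |w|=1.$$
Then
$$x^a=\chi(a)\,z^{n(a)}w^{m(a)}e^{\ell_a(z,w)},$$
where $\pi=(n,m):A\to\mathbb Z^2$ is a homomorphism and $\pi(a_1),\pi(a_2)$ are independent. Every monomial $z^nw^m$ of $e^{\ell_a}$ satisfies $0\le m\le n$. We use the maximum norm on $\mathbb Z^2$.

For $f=\sum_{n\ge0,\,m\in\mathbb Z}f_{n,m}z^nw^m$, put
$$\|f\|_R=\sum|f_{n,m}|R^n .$$
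This norm is submultiplicative, and $\log\|f\|_R$ is a non-decreasing convex function of $\log R$.

Put $[a]_R=\|\ell_a\|_R$. Fix $R_*\le\frac14$ such that $[a]_{2R_*}<\infty$ for all $a$. Let
$$n_b=pb_1+(p+1)b_2,\qquad E=\{b\in\mathbb Z_{\ge0}^2:0<n_b<p(p+1)\}.$$
For $R\le R_*$ and every $w$ with $|w|=1$,
$$\max_{b\in E}|\tau_b(a)|R^{n_b}\ \le\ \max_{|z|\le R}|\ell_a(z,w)|\ \le\ [a]_R\ \le\ C\max_{b\in E}|\tau_b(a)|R^{n_b}. \tag{2}$$

Indeed, if $b\in E$, no other $b'\in\mathbb Z_{\geq0}^2$ has $n_{b'}=n_b$. So the first inequality is Cauchy's estimate. For the last, $E$ contains all non-zero $b$ of total degree less than $p$. By equivalence of norms, the terms outside $E$ contribute at most $C(R/R_*)^{p(p+1)}\max_{E}|\tau_b(a)|$.

By (2), there is $\beta\in(0,1]$ such that
$$\max_{|z|\le R/8}|\ell_a(z,w)|\ge\beta[a]_R\qquad(a\in A,\ R\le R_*,\ |w|=1). \tag{3}$$

**Lemma 6.** *There is $\gamma\in(0,1)$, depending only on $\beta$, with the following property. Let $\ell,f_1,f_2$ be holomorphic near the closed unit disc, with $|\ell|\le M$ and $|f_i|\le1$ on that disc. Suppose that*
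$$\ell(0)=0,\qquad\max_{|z|\le1/8}|\ell|\ge\beta M,\qquad\max_{|z|\le1/2}|f_1+e^\ell f_2|\le e^{-M}.$$
*Then $|f_1|,|f_2|\le2e^{-\gamma M}$ on $|z|\le\frac14$.*

*Proof.* Apply the Borel–Carathéodory inequality to $\pm\ell$. It gives points $z_1,z_2$ of modulus at most $\frac14$ with $\operatorname{Re}\ell(z_1)\le-\beta M/2$ and $\operatorname{Re}\ell(z_2)\ge\beta M/2$.

We have $|\ell'|\le2M$ on $|z|\le\frac12$. So these bounds hold with $\beta M/4$ in place of $\beta M/2$ on the discs $|z-z_i|\le\beta/8$. The last hypothesis then gives $|f_i|\le2e^{-\beta M/4}$ on the $i$-th disc.

Now apply Hadamard's three circles theorem to $f_i$, with centre $z_i$ and radii $\beta/8,\frac12,\frac34$. The middle disc contains $|z|\le\frac14$. ∎

### 4.2. Regular sets

Let $V\subset A$ be finite and non-empty. A radius $R\in(0,R_*]$ is *admissible* for $V$ if $[s-s']_R\le1$ for all $s,s'\in V$. All sufficiently small radii are admissible.

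A *normalized sum* on $V$ is a function
$$F=\sum_{s\in V}\pm x^{s-o},$$
where the base point $o\in V$ minimizes $n$ on $V$. For admissible $R$ we have $\|F\|_R\le e|V|$.

**Definition.** Let $K\ge3$. A finite set $U\subset A$ is *$K$-regular* if $|U|\le2^K$ and
$$\|F\|_R\ge R^K,\qquad\|F\|_R\le2^K\|F\|_{R/2}$$
for every non-empty $V\subset U$, every normalized sum $F$ on $V$, and every $R$ admissible for $V$.

Singletons are $K$-regular. Regularity passes to subsets and persists when $K$ increases. If $U$ is regular, then $(x^s)_{s\in U}$ is dissociated. We now give two ways to glue regular sets, each multiplying $K$ by only a constant.

Both use the following computation. Suppose $|V|\le2^K$, and $V$ is partitioned into non-empty $K$-regular sets $V_i$. Let $F$ be a normalized sum on $V$, and number the pieces so that its base point $o=o_1$ lies in $V_1$. Write
$$F=\sum_ix^{o_i-o}F_i,\qquad d_i=n(o_i-o)\ge0,\qquad\Sigma(R)=\sum_iR^{d_i}\|F_i\|_R,$$
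where $F_i$ is a normalized sum on $V_i$ with base point $o_i$. If $R$ is admissible for every $V_i$, then
$$\Sigma(R)\ge R^K,\qquad\Sigma(R)\le2^{4K}\,\Sigma(R/2). \tag{4}$$

The first inequality comes from the term $i=1$. For the second, the terms with $d_i>2K$ contribute at most $e2^KR^{2K}\le\frac12R^K\le\frac12\Sigma(R)$. Each other term decreases by a factor of at most $2^{3K}$ when $R$ is halved.

**Lemma 7 (separated leading monomials).** *Let $U$ be a union of $K$-regular sets $U_i$ whose images $\pi(U_i)$ are at mutual distance greater than $6K$. If $|U|\le2^K$, then $U$ is $6K$-regular.*

*Proof.* Let $V\subset U$ be non-empty, and use the notation above for its non-empty intersections with the $U_i$. Let $R$ be admissible for $V$, and put $G_i=x^{o_i-o}F_i$. For $R'\le R$, the norm $\|G_i\|_{R'}$ is within a factor $e$ of $(R')^{d_i}\|F_i\|_{R'}$.

A monomial of $x^{s-o}$ with $z$-degree at most $6K$ has its exponent in $\pi(s-o)+[0,6K]^2$. Hence the parts of the $G_i$ of degree at most $6K$ have disjoint supports. By (4), the parts of higher degree have total norm at radius $R/2$ at most
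$$e2^{-6K}\Sigma(R)\le e2^{-2K}\Sigma(R/2).$$
Therefore
$$\|F\|_{R/2}\ge(e^{-1}-e2^{-2K})\,\Sigma(R/2)\ge\tfrac14\Sigma(R/2).$$
This gives $\|F\|_R\ge\frac14(R/2)^K\ge R^{6K}$. It also gives
$$\|F\|_R\le e\Sigma(R)\le4e\,2^{4K}\|F\|_{R/2}\le 2^{6K}\|F\|_{R/2}.\qquad∎$$

Put $C_1=15/\gamma$.

**Lemma 8 (separated unit parts).** *Let $U_1,U_2$ be $K$-regular. Put $U=U_1\cup U_2$ and $M=C_1K$. Suppose that $|U|\le2^K$ and $\operatorname{diam}\pi(U)\le2^K$. Suppose also that*
$$[s_1-s_2]_{R_*}\ge M,\qquad[s_1-s_2]_R\ge M\,[s-s']_R$$
*whenever $s_1\in U_1$, $s_2\in U_2$, $R\le R_*$, and $s,s'$ lie in the same $U_i$. Then $U$ is $5M$-regular.*

*Proof.* The sets $U_1,U_2$ are disjoint, and it suffices to consider $V\subset U$ meeting both. With the notation above and $g=o_2-o_1$, write
$$F=f_1+e^{\ell_g}f_2,\qquad f_1=F_1,\qquad f_2=\chi(g)z^{n(g)}w^{m(g)}F_2 .$$
Thus $\Sigma(R)=\|f_1\|_R+\|f_2\|_R$.

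Choose $R_1\le R_*$ with $[g]_{R_1}=M$. This radius is admissible for $V_1$ and for $V_2$, and it exceeds every radius admissible for $V$. Put $B=\Sigma(R_1)$. We claim that
$$\|F\|_{R_1/2}\ge e^{-M}B. \tag{5}$$

Suppose not. For each $w$ with $|w|=1$, inequality (3) allows us to apply Lemma 6 to $\ell_g(R_1z,w)$ and $f_i(R_1z,w)/B$. We obtain
$$|f_i(z,w)|\le2e^{-15K}B\qquad(|z|\le R_1/4,\ |w|=1).$$
Every monomial $z^nw^m$ of $f_i$ satisfies $|m|\le2^K+n$. Cauchy's estimates therefore give
$$\Sigma(R_1/8)\le4e^{-15K}B\sum_{n\ge0}(2^{K+1}+2n+1)2^{-n}\le20\cdot2^Ke^{-15K}B<2^{-12K}B .$$
This contradicts (4), applied three times. So (5) holds.

Since $\|F\|_{R_1}\le e^MB$, the ratio $\|F\|_R/\|F\|_{R/2}$ is at most $e^{2M}\le2^{3M}$ at $R=R_1$. By convexity, the same bound holds for all $R\le R_1$.

Finally, given $R\le R_1$, at most $\log_2(1/R)$ halvings take $R_1$ to a radius at most $R$. Hence, by (5) and (4),
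$$\|F\|_R\ge R^{3M}\|F\|_{R_1}\ge R^{3M}e^{-M}R_1^K\ge R^{5M}.\qquad∎$$

## 5. Regular sets along the walk

Put $Y_t=\pi(S_t)$. Elements $x^a$ with distinct $\pi(a)$ are dissociated, as one sees from the terms of lowest degree in $z$. So Lemma 4 applies if $Y$ is transient. **Assume from now on that $Y$ is recurrent.**

### 5.1. Three estimates

None of these estimates requires a moment assumption.

Let $\Theta$ be the set of non-zero homomorphisms among $\operatorname{Re}\tau_b$ and $\operatorname{Im}\tau_b$, for $b\in E$. It is finite and non-empty, and its members vanish at $a_1$ and $a_2$. For $t\ge1$, $y\in\mathbb Z^2$, $\tau\in\Theta$ and any interval $I$,
$$\mathbb P(Y_t=y,\ \tau(S_t)\in I)\le\frac Ct\,\mathbb P(\tau(S_t)\in I)+e^{-ct}. \tag{6}$$

To see this, write the step law as a mixture of the uniform law on $\{0,a_1,a_2\}$ and another law. Condition on which steps are of the first kind, and on the values of all other steps. This determines $\tau(S_t)$. Except with probability $e^{-ct}$, at least a fixed positive proportion of the steps are of the first kind. In that case the largest trinomial probability is at most $C/t$, which proves (6).

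Let $g_t(y)=\sum_{s=0}^t\mathbb P(Y_s=y)$ and $g_t=g_t(0)$. Then $g_t\to\infty$. Taking $I=\mathbb R$ in (6) gives $g_t-g_s\le C\log(t/s)$ for $1\le s\le t$.

**Lemma 9.** *For $1\le s<t$ and $W\ge2$,*
$$\mathbb P\big(|Y_i|\le W\text{ for some }i\in(s,t]\big)\le\frac{g_{2t}-g_s}{g_t-C\log W},$$
*provided the denominator is positive.*

*Proof.* The steps of $Y$ generate $\pi(A)\cong\mathbb Z^2$. Their characteristic function $\phi$ therefore satisfies $|1-\phi(\theta)|\ge c|\theta|^2$ on the dual torus. For $y\in\pi(A)$ with $|y|\le W$, Fourier inversion gives
$$|g_t(y)-g_t|\le C\int\frac{\min(1,W|\theta|)}{|\theta|^2}\,d\theta\le C\log W .$$
Starting from the first $i\in(s,t]$ with $|Y_i|\le W$, the expected number of visits to $0$ up to time $2t$ is thus at least $g_t-C\log W$. The total expected number of visits to $0$ during $(s,2t]$ is $g_{2t}-g_s$. ∎

**Lemma 10.** *Let $(Z_t)$ be a real random walk started at $0$. Suppose $\mathbb P(\max_{t\le t_0}|Z_t|\ge r)\ge q$, where $r,q>0$. For $T\ge64q^{-3}t_0$ and $W\ge1$,*
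$$\sum_{t\le T}\mathbb P(|Z_t|\le Wr)\le C\,W\,t_0^{1/3}\,T^{2/3},$$
*where $C$ is absolute.*

*Proof.* Etemadi's inequality [Et] states that
$$\mathbb P\Big(\max_{t\le t_0}|Z_t|\ge r\Big)\le3\max_{s\le t_0}\mathbb P(|Z_s|\ge r/3).$$
So there is $s\in[1,t_0]$ with $\mathbb P(|Z_s|\ge r/3)\ge q/3$.

Among closed intervals of length $r/6$, let $I_0$ maximize $\mathbb P(Z_s\in I_0)$, and call the maximum $1-\alpha$. Put $Q=\lceil(T+1)/s\rceil$, so that $Q^{-1/3}\le q/4$. We claim that every interval $I$ of length $r/6$ satisfies
$$\sum_{0\le i<Q}\mathbb P(Z_{is}\in I)\le CQ^{2/3}.$$

Suppose $\alpha\ge Q^{-1/3}$. The Kolmogorov–Rogozin inequality [Ro] gives $\mathbb P(Z_{is}\in I)\le C(i\alpha)^{-1/2}$ for $i\geq1$, and the claim follows.

Suppose instead that $\alpha<Q^{-1/3}$. Then $\alpha<q/3$, so $I_0$ meets $\{|y|\ge r/3\}$. Hence $I_0$ lies in $[r/6,\infty)$ or in $(-\infty,-r/6]$. During a run of increments in $I_0$, the walk $(Z_{is})_i$ visits $I$ at most twice. The expected number of visits is therefore at most $2(1+\alpha Q)$, and the claim follows again.

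The claim is uniform in $I$, so it applies to each residue class of times modulo $s$. Sum over these classes, and cover $[-Wr,Wr]$ by at most $13W$ intervals. ∎

### 5.2. At most one cluster of returns at each scale

For large $j$, put
$$K_j=2^{j^2},\qquad W_j=K_{j+2},\qquad t_j=\min\{t:g_t\ge j^4\}.$$
Thus $j^4\le g_{t_j}\le j^4+1$ and $\log W_j=O(j^2)$. Lemma 9 gives
$$\mathbb P\big(|Y_t|\le2W_j\text{ for some }t\in(t_j,t_{j+1}]\big)\le C/j, \tag{7}$$
$$\mathbb P\big(|Y_t|\le W_j\text{ for some }t\in(t_j,W_j^{12}t_j]\big)\le C/j^2. \tag{8}$$

For $\tau\in\Theta$, choose a quantile $r_{\tau,j}$ such that
$$\mathbb P\Big(\max_{t\le t_j}|\tau(S_t)|>r_{\tau,j}\Big)\le j^{-2}\le\mathbb P\Big(\max_{t\le t_j}|\tau(S_t)|\ge r_{\tau,j}\Big).$$
The walk $\tau(S_t)$ is almost surely unbounded, so $r_{\tau,j}\ge1$ for large $j$.

Let $\sigma$ be the first $t\in(t_j,t_{j+1}]$ with $|Y_t|\le W_j$, and put $\sigma=\infty$ if there is none. Let $\mathcal E_j$ be the event that either $\sigma=\infty$ or all of the following hold:

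* **(E1)** $|Y_t|>W_j$ for all $t\in(\sigma+t_j,t_{j+1}]$.
* **(E2)** $|\tau(S_t)|\le r_{\tau,j}$ and $|\tau(S_{\sigma+t}-S_\sigma)|\le r_{\tau,j}$ for all $0\le t\le t_j$ and $\tau\in\Theta$.
* **(E3)** $|\tau(S_\sigma)|\ge W_jr_{\tau,j}$ for all $\tau\in\Theta$.

**Lemma 11.** $\mathbb P(\mathcal E_j^c)=O(j^{-2})$.

*Proof.* By the strong Markov property and (7), the probability that $\sigma<\infty$ and (E1) fails is at most $(C/j)^2$. The corresponding probability for (E2) is at most $2|\Theta|j^{-2}$.

Put $T_0=W_j^{12}t_j$. By (8), $\mathbb P(\sigma\le T_0)=O(j^{-2})$. By (6), the probability that $T_0<\sigma<\infty$ and (E3) fails for a given $\tau$ is at most
$$CW_j^2\sum_{t>T_0}\Big(\frac1t\,\mathbb P\big(|\tau(S_t)|\le W_jr_{\tau,j}\big)+e^{-ct}\Big).$$
Apply Lemma 10, with $t_0=t_j$ and $q=j^{-2}$, on each interval $(2^iT_0,2^{i+1}T_0]$. The expression is
$$O\big(W_j^3(t_j/T_0)^{1/3}\big)=O(W_j^{-1}).\qquad∎$$

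### 5.3. End of the proof of Proposition 3

For each $j$, partition $\mathbb Z^2$ into square cells of side $W_j$, using a grid with a uniformly random shift. These shifts are independent of the walk.

Call a point *$j$-clear* if, measured from the lower left corner of its cell, both its coordinates are at least $K_{j+1}$. A given point fails to be $j$-clear with probability at most $2K_{j+1}/W_j$, which is summable in $j$. Two $j$-clear points in different cells are at distance greater than $K_{j+1}$.

Fix a large $j_0$ and put $L=t_{j_0}+1$. Let $\mathcal T$ be the set of positive multiples $i$ of $L$ such that, for every $j\ge j_0$:

* the point $Y_i$ is $j$-clear;
* the shifted walk $(S_{i+t}-S_i)_{t\ge0}$ satisfies $\mathcal E_j$.

By Lemma 11 and a union bound, property 2 of Proposition 3 holds if $j_0$ is large enough.

Property 1 follows from the next claim, because every finite subset of $\mathcal T$ satisfies its hypotheses for large $j$.

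**Claim.** *Let $j\ge j_0$. Let $J\subset\mathcal T$ satisfy $\operatorname{diam}J\le t_j$ and $\operatorname{diam}\{Y_i:i\in J\}\le W_j$. Then $i\mapsto S_i$ is injective on $J$, and its image $S(J)$ is $K_j$-regular.*

*Proof.* For $j=j_0$, the set $J$ has at most one element. Assume the claim for $j$, and let $J$ satisfy the hypotheses for $j+1$. All numerical inequalities below hold once $j_0$ is large enough.

*Step 1: one cell.* Let $J'\neq\emptyset$ be the set of times in $J$ at which $Y$ lies in a given cell of level $j$. Let $i=\min J'$. The event $\mathcal E_j$ for the walk shifted by $i$ gives $J'=J_1\sqcup J_2$, where
$$J_1\subset i+[0,t_j],\qquad J_2\subset i+[\sigma,\sigma+t_j],$$
and $J_2$ may be empty. By induction, $S$ is injective on each part, and $U_1=S(J_1)$ and $U_2=S(J_2)$ are $K_j$-regular.

Suppose $J_2\neq\emptyset$. Let $s_1\in U_1$ and $s_2\in U_2$, and let $s,s'$ both lie in $U_1$ or both in $U_2$. By (E2) and (E3),
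$$|\tau(s_1-s_2)|\ge(W_j-2)r_{\tau,j},\qquad|\tau(s-s')|\le2r_{\tau,j}\qquad(\tau\in\Theta).$$
Together with (2) and $r_{\tau,j}\ge1$, this gives
$$[s_1-s_2]_{R_*}\ge cW_j,\qquad[s_1-s_2]_R\ge cW_j\,[s-s']_R\quad(R\le R_*).$$
In particular $U_1\cap U_2=\emptyset$. We have $cW_j\ge2C_1K_j$ and $W_j\le2^{2K_j}$, so Lemma 8 applies with $K=2K_j$.

Whether or not $J_2$ is empty, $S$ is therefore injective on $J'$. The set $S(J')$ is $10C_1K_j$-regular and has at most $2^{K_j+1}$ elements.

*Step 2: all cells.* Put $K=10C_1K_j$. At most $(W_{j+1}+1)^2$ cells are involved, so
$$|J|\le(W_{j+1}+1)^2\,2^{K_j+1}\le2^K.$$
The $\pi$-images of the sets coming from different cells are at distance greater than $K_{j+1}\ge6K$. Hence $S$ is injective on $J$. By Lemma 7, $S(J)$ is $6K$-regular, and so $K_{j+1}$-regular. ∎

This proves Proposition 3 and Theorem 1(b).

## 6. Proof of Theorem 1(a)

We combine counting by height, as in [BS], with the "cautiousness" idea of [EF]. Let $\mu$ be non-degenerate and symmetric, with finite second moment.

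**Lemma 12.** *Suppose the domain $D=\mathbb ZA/\mathfrak p$, with its natural $A$-action, is a normal subgroup of $G$ that is central in $N$. If $\min\{\dim D,\operatorname{rank}\Lambda_D\}\le2$, then every bounded $\mu$-harmonic function factors through $G/D$.*

*Proof.* Fix a non-zero $f\in D$. Let $\nu$ be a power of $(\delta_e+\mu)/2$ charging $f$, and use the notation of (1).

Let $\mathrm H_t(\omega)\le t\log 2$ be the entropy of $F_t$ for fixed $\omega$. It is subadditive along the shift. By Kingman's theorem, $\mathrm H_t(\omega)/t$ converges almost surely and in mean to a constant $h_0$. We first show that $h_0=0$.

*Suppose $\operatorname{rank}\Lambda_D\le2$.* The walk $x^{S_t}$ on $\Lambda_D$ is recurrent, so it visits $r_t=o(t)$ points by time $t$, almost surely. Grouping equal terms in (1) and using concavity gives
$$\mathrm H_t(\omega)\le r_t\log(1+t/r_t)=o(t).$$

*Suppose $\dim D\le2$.* The fraction field of $D$ is finite over the fraction field of a ring $P$, where $P$ is $\mathbb Z$, or $\mathbb Z[y]$, or a polynomial ring in at most two variables over a finite prime field. In a fixed basis, the generators of $A$ and their inverses act by matrices over $q^{-1}P$, for some non-zero $q\in P$.

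Fix $\varepsilon>0$ and put $\rho=\lceil\varepsilon\sqrt t\rceil$. Suppose $S_1,\dots,S_t$ all have word length at most $\rho$. Then the matrix of $q^\rho F_t/f$ has polynomial entries of degree at most $C\rho$. In characteristic zero, their coefficients are integers of size at most $tC^\rho$. Counting these matrices gives
$$\mathrm H_t(\omega)\le C\rho(\rho+\log t)=(C\varepsilon^2+o(1))\,t,$$
with $C$ independent of $\varepsilon$. By Donsker's theorem, the probability of this confinement event stays bounded below as $t\to\infty$. Hence $h_0\le C\varepsilon^2$ for every $\varepsilon$, so $h_0=0$.

Now let $I_t=I(\epsilon_1;F_t\mid\omega)$ be the conditional mutual information. The chain rule and stationarity give
$$\mathrm H(F_t\mid\omega)=\sum_{i=1}^tI(\epsilon_i;F_t\mid\omega,\epsilon_1,\dots,\epsilon_{i-1})=I_1+\dots+I_t.$$
Thus $\liminf I_t=0$.

Given that the first step is marked, $X_t$ has law $\nu^{*(t-1)}$ if $\epsilon_1=0$, and law $\delta_f*\nu^{*(t-1)}$ if $\epsilon_1=1$. Pinsker's inequality, averaged over $\omega$, yields
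$$\|\delta_f*\nu^{*(t-1)}-\nu^{*(t-1)}\|_1^2\le CI_t/\eta .$$
Hence every bounded harmonic function satisfies $h(gf)=h(g)$ for all $g$. Since $f\in D$ was arbitrary, the lemma follows. ∎

Assume $\kappa\le2$. Let $N'$ be the largest submodule of the last term $N_c$ such that all bounded harmonic functions factor through $G/N'$.

Suppose $N'\ne N_c$. Since $\mathbb ZA$ is Noetherian, $N_c/N'$ contains a submodule $\mathbb ZA/\mathfrak p$ with $\mathfrak p$ prime. This domain occurs, so Lemma 12 applied to $G/N'$ contradicts the maximality of $N'$.

Thus all bounded harmonic functions factor through $G/N_c$. By induction on $c$, they factor through the abelian group $A$. They are then constant by the Choquet–Deny theorem. ∎

## 7. Consequences

**Proof of Corollary 2.** A non-amenable group has no non-degenerate Liouville measure [KV], so we may assume that $G$ is amenable.

Suppose $G\le GL_n(\mathcal R)$. We may take the commutative ring $\mathcal R$ to be finitely generated, hence Noetherian. By the Tits alternative [Ti] and the Kolchin–Mal'cev theorem, some finite-index subgroup $G_0$ is triangularizable over the algebraic closure of $\operatorname{Frac}(\mathcal R/\mathfrak q)$, for each of the finitely many minimal primes $\mathfrak q$.

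Any product of $n$ matrices $g-1$, with $g\in[G_0,G_0]$, therefore has entries in the nilradical of $\mathcal R$. The nilradical is nilpotent, so these matrices generate a nilpotent ring. Hence $[G_0,G_0]$ is a nilpotent group. Theorem 1 thus applies in all cases, and it gives the equivalence of 1 and 2.

Now suppose $\kappa\le2$, and let $G'\le G$ be finitely generated. Intersect $G_0$ and the series $(N_i)$ with $G'$. The resulting abelian quotient is a subgroup $A'\le A$.

A domain $\mathbb ZA'/\mathfrak p'$ occurring for $G'$ is a subquotient of a cyclic $\mathbb ZA$-submodule of some $N_i/N_{i+1}$. That submodule has a finite filtration whose factors are occurring domains $\mathbb ZA/\mathfrak p_l$. The product of the ideals $\mathfrak p_l\cap\mathbb ZA'$ annihilates it, so one of these ideals lies in $\mathfrak p'$.

Hence $\mathbb ZA'/\mathfrak p'$ is a quotient of the subring generated by $A'$ in some $\mathbb ZA/\mathfrak p_l$. Neither dimension nor rank increases in passing to this finitely generated subring or to its quotient. So $\kappa\le2$ for $G'$ as well. ∎

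**The question of Erschler and Frisch.** Let $G_0$ be a finitely generated upper-triangular group over a field of characteristic zero. A pair $i<j$ is *valid* in the sense of [EF] if some unipotent element of $G_0$, restricted to rows and columns $i,\dots,j$, equals $I+\lambda E_{ij}$ with $\lambda\ne0$. The associated *block*, which we take modulo scalar matrices, is
$$\mathbb Z[\Lambda]\rtimes\Lambda,\qquad\Lambda=\{g_{ii}/g_{jj}:g\in G_0\}.$$
After passing to a finite-index subgroup, all the groups $\Lambda$ are torsion-free. The following corollary therefore answers [EF, Question 1] positively.

**Corollary 13.** *Suppose a valid block with torsion-free $\Lambda$ contains $\mathbb Z\wr\mathbb Z^2$ but is not isomorphic to it. Then no non-degenerate finite-entropy measure on $G_0$, or on a group containing $G_0$ with finite index, is Liouville.*

*Proof.* The commutator subgroup of $\mathbb Z\wr\mathbb Z^2$ is a faithful $\mathbb Z[\mathbb Z^2]$-module, and it lies in $\mathbb Z[\Lambda]$. So $\Lambda$ contains two algebraically independent elements, and $\dim\mathbb Z[\Lambda]\ge3$. If $\Lambda$ had rank 2, the block would be $\mathbb Z\wr\mathbb Z^2$. Hence its rank is at least 3.

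Restriction to rows and columns $i,\dots,j$ defines a quotient of $G_0$. In this quotient, $I+\lambda E_{ij}$ is central in the unipotent subgroup and generates the module $\mathbb Z[\Lambda]$. Apply Theorem 1(b) to the quotient. ∎
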